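\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\let\geq\geqslant
\let\leq\leqslant
\let\epsilon\varepsilon
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\HS}{\mathrm{HS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{On the Density of Transitive Tournaments\\ at a Given Density of Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotically minimal density of the transitive tournament~$\Tr_4$ among tournaments with any given density of~$\Tr_3$. This proves the conjecture of Linial and Morgenstern on cycles of lengths three and four, which was known when the density of cyclic triangles is at least~$1/36$. We also describe all extremal limit objects. For every~$k\geq 4$ we strengthen the theorem of Coregliano and Razborov that the density of~$\Tr_k$ is minimized precisely by quasi-random tournaments, and we find the exact rate at which the minimum starts to grow when the density of~$\Tr_3$ leaves its random value.
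\end{abstract}

Once the minimal density of a small combinatorial object inside a large one is known, it is natural to ask how this minimum changes when the density of a second object is prescribed. The best known example is the problem of minimizing the density of cliques in a graph of given edge density, solved by Razborov~\cite{Raz08} for triangles and by Reiher~\cite{Rei16} in general. There the answer is a curve made of infinitely many algebraic arcs, one for each number of parts in the extremal construction.

\bigskip

This note is about a problem of the same kind for tournaments. Fix a convergent sequence of tournaments, and let~$\phi(T)$ be the limit density of~$T$ as an unlabelled sub-tournament. Coregliano and Razborov~\cite{CR17} (see also~\cite[Exercise~10.44]{Lov93}) proved that the transitive tournament~$\Tr_k$ of order~$k$ satisfies
\begin{equation}\label{eq:CR}
r_k:=\frac{2^{\binom k2}}{k!}\,\phi(\Tr_k)\geq 1,
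\end{equation}
and that for~$k\geq4$ equality holds only for sequences that are quasi-random in the sense of Chung and Graham~\cite{CG91}. Their theorem has since been extended to other oriented graphs~\cite{FHMZ24} and, for nearly regular hosts, to some non-transitive tournaments~\cite{KKKLV26}. Their proof gives the more precise estimate~$r_k\geq r_3^{k-2}$, and so raises the question of how small~$r_k$ can be when~$r_3$ is given.

For~$k=4$, Linial and Morgenstern~\cite{LM16} showed that this is the same as minimizing the density of~$4$-cycles at a given density of the cyclic triangle~$\vec C_3$, and they conjectured the answer. For~$z\in(0,1]$, put
\begin{equation}\label{eq:qz}
q=\lfloor 1/z\rfloor,\qquad z'=1-qz.
\end{equation}
Split the vertices into~$q$ parts of relative size~$z$ and one part of relative size~$z'$, orient the arcs between the parts transitively, and orient the arcs inside the parts at random. As~$z$ varies, these \emph{random blow-ups} realize every positive value of~$\phi(\vec C_3)$. The conjecture~\cite[Conjecture~2.2]{LM16} says that they are optimal, that is,
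\begin{equation}\label{eq:LM}
\phi(\vec C_3)=\frac{qz^3+z'^3}{4}\quad\Longrightarrow\quad
\phi(\Tr_4)\geq 1-(qz^3+z'^3)+\frac38\,(qz^4+z'^4).
\end{equation}
The case~$z=1$ is~\eqref{eq:CR} for~$k=4$, and the case~$z=1/2$ was settled in~\cite{LM16}. Chan, Grzesik, Kr\'al' and Noel~\cite{CGKN20} proved~\eqref{eq:LM} for~$z\geq1/3$, that is, for~$\phi(\vec C_3)\geq 1/36$, and they found all extremal limits for~$z\geq 1/2$. Ma and Tang~\cite{MT22} carried their spectral method over to longer cycles in tournaments that are close to regular. As far as we know, the conjecture has remained open for every~$z<1/3$.

Our main result proves~\eqref{eq:LM} for all~$z$. Together with the sharp upper bound~$\phi(\Tr_4)\leq2\phi(\Tr_3)-1$ and the interpolation argument from~\cite{LM16}, it completes the description of all possible pairs~$(\phi(\Tr_3),\phi(\Tr_4))$. We also extend the characterization of extremal limits to all~$z$.

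As in~\cite{CGKN20}, we express densities through the skew-symmetric part of the adjacency matrix. However, the proof of~\eqref{eq:LM} does not estimate the eigenvalues of this matrix. Instead, we construct from the score function alone an orthogonal family of functions which imitate the indicators of the parts of a random blow-up, although they may take negative values. They define a copy of a random blow-up acting on the same space as the given tournament and having the same scores. The two are then compared by convexity.

\medskip

For every~$k\geq4$ we deduce a lower bound on~$r_k$ that is strictly larger than~$r_3^{k-2}$ whenever~$r_3>1$. We also show that the minimum of~$r_k$ subject to~$r_3=1+v$ equals
\[
1+\left(\binom k3+o(1)\right)v\qquad(v\to0).
\]
For~$k\geq5$ we do not determine this minimum at a fixed~$v$. The last formula does show that the blow-ups above cease to be optimal, so~$k=4$ is the only order for which they give the whole answer.

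In Section~\ref{sec:traces} we express densities as traces and collect two elementary lemmas. Section~\ref{sec:minimum} contains the proof of~\eqref{eq:LM} (Theorem~\ref{thm:main}), and Section~\ref{sec:extremal} treats the case of equality (Theorem~\ref{thm:extremal}). The bounds for larger~$k$ are in Section~\ref{sec:larger} (Theorems~\ref{thm:allk} and~\ref{thm:slope}).

\section{Densities as Traces}\label{sec:traces}

A \emph{tournamenton} on a probability space~$\Omega$ is a measurable function~$W\colon\Omega^2\to[0,1]$ with~$W(x,y)+W(y,x)=1$. Every convergent sequence of tournaments has a tournamenton as its limit, and every tournamenton arises in this way; see~\cite[\S2]{CGKN20}. Quasi-random sequences correspond to~$W=1/2$. In this language
\[
r_k=r_k(W)=\int\prod_{1\leq i<j\leq k}2W(x_i,x_j)\dd x_1\cdots\mathrm dx_k.
\]

We identify a kernel with its integral operator on the real space~$L^2(\Omega)$. We write~$\one$ for the constant function~$1$, and~$f\otimes g$ for the operator~$u\mapsto\ip gu f$. Let
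\[
M=2W,\qquad J=\one\otimes\one,\qquad U=M-J,\qquad d=U\one,\qquad v=\|d\|^2.
\]
The operator~$U$ is skew-symmetric, and~$s=W\one=(\one+d)/2$ is the \emph{score function}. For~$\ell\geq3$ we put~$c_\ell=c_\ell(W)=\tr M^\ell$. This is~$2^\ell$ times the homomorphism density of the directed~$\ell$-cycle, and it is continuous in~$W$ with respect to the~$L^2$-norm.

Since~$JUJ=JU^3J=0$, $JU^2J=-vJ$ and~$\tr U^3=0$, we have
\begin{equation}\label{eq:traces}
\tr(J+U)^3=1-3v,\qquad \tr(J+U)^4=1-4v+\tr U^4.
\end{equation}
These identities, also used in~\cite{CGKN20}, hold for every skew-symmetric Hilbert--Schmidt operator~$U$ with~$\|U\one\|^2=v$. They show in particular that~$c_3\in[0,1]$.

Let~$R_4$ be the strongly connected tournament of order~$4$. Then~$\phi(\vec C_3)=c_3/4$ and~$\phi(R_4)=3c_4/8$. The number of cyclic triangles is~$0$ in~$\Tr_4$, $2$ in~$R_4$, and~$1$ in the other two tournaments of order~$4$, so~$4\phi(\vec C_3)=1-\phi(\Tr_4)+\phi(R_4)$. It follows that
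\begin{equation}\label{eq:r34}
r_3=1+v=\frac{4-c_3}3,\qquad r_4=c_4+8v=1+4v+\tr U^4.
\end{equation}

We call~$W$ the \emph{ordered sum} of its restrictions~$W_1,\dots,W_m$ to the parts of a partition~$\Omega=\Omega_1\cup\dots\cup\Omega_m$ if~$W=1$ a.e.\ on~$\Omega_i\times\Omega_j$ whenever~$i>j$. Here each part carries the normalized measure. A closed walk cannot leave a part, so in this case
\begin{equation}\label{eq:sum}
c_\ell(W)=\sum_i|\Omega_i|^\ell\,c_\ell(W_i).
\end{equation}
Random blow-ups are the ordered sums in which every~$W_i$ equals~$1/2$.

Let~$\cK$ be the set of non-increasing sequences~$a=(a_1,a_2,\dots)$ of non-negative reals with sum at most~$1$, and let~$P_\ell(a)=\sum_i a_i^\ell$. The set~$\cK$ is compact under pointwise convergence. Since~$a_i\leq1/i$, the functions~$P_\ell$ are continuous on it for~$\ell\geq2$.

With the notation~\eqref{eq:qz}, the map~$z\mapsto qz^3+z'^3$ is continuous, and its derivative~$3q(z^2-z'^2)$ is positive when~$1/z$ is not an integer. It is therefore an increasing bijection of~$(0,1]$ onto itself. For~$c=qz^3+z'^3$ we define
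\[
a(c)=(\underbrace{z,\dots,z}_{q},z',0,0,\dots),\qquad G(c)=P_4(a(c))=qz^4+z'^4.
\]
We also put~$a(0)=0$ and~$G(0)=0$; then~$G$ is continuous on~$[0,1]$. By~\eqref{eq:r34}, the conjecture~\eqref{eq:LM} is the inequality~$c_4\geq G(c_3)$.

The next lemma is essentially~\cite[Lemma~2.7]{LM16}; see~\cite{MT22} for other exponents. We include a short proof because we need uniqueness in~$\cK$.

\begin{lemma}\label{lem:power}
For every~$c\in[0,1]$, the sequence~$a(c)$ is the unique minimizer of~$P_4$ on~$\{a\in\cK:P_3(a)=c\}$.
\end{lemma}

\begin{proof}
We may assume that~$c>0$. Let~$a$ be a minimizer, which exists by compactness. If~$P_1(a)<1$, insert a small entry~$\epsilon$ and replace~$a_1$ by~$(a_1^3-\epsilon^3)^{1/3}$. This preserves~$P_3$ and changes~$P_4$ by~$-\frac43a_1\epsilon^3+O(\epsilon^4)<0$. Hence~$P_1(a)=1$.

Suppose that three entries of~$a$ are~$\alpha>\beta\geq\gamma>0$, and write
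\[
Q(t)=(t-\alpha)(t-\beta)(t-\gamma)=t^3-S_1t^2+S_2t-S_3.
\]
For small~$\epsilon>0$, the polynomial~$Q(t)+\epsilon(S_1-t)$ still has three positive roots. Indeed, if~$\beta=\gamma$, then~$Q$ has a local maximum at its double root, and the perturbation is positive there. The new roots have elementary symmetric functions~$S_1$, $S_2-\epsilon$ and~$S_3-\epsilon S_1$. By Newton's identities
\[
\alpha^3+\beta^3+\gamma^3=S_1^3-3S_1S_2+3S_3,\qquad
\alpha^4+\beta^4+\gamma^4=S_1^4-4S_1^2S_2+4S_1S_3+2S_2^2,
\]
passing to the new roots preserves~$P_1$ and~$P_3$ and changes~$P_4$ by~$2(S_2-\epsilon)^2-2S_2^2<0$. This is impossible. So at most one positive entry of~$a$ is smaller than~$a_1$, and~$a=a(c)$.
\end{proof}

We also use the convexity of~$U\mapsto\tr U^4$, in the following quantitative form.

\begin{lemma}\label{lem:convex}
If~$U$ and~$U_0$ are skew-symmetric Hilbert--Schmidt operators and~$E=U-U_0$, then
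\[
\tr U^4\geq\tr U_0^4+4\tr(U_0^3E)+\tfrac13\tr E^4.
\]
\end{lemma}

\begin{proof}
Put~$\alpha=\|U^2-U_0^2\|_\HS$ and~$\beta=\|EU_0\|_\HS=\|U_0E\|_\HS$. Expanding, we get
\[
\alpha^2+2\beta^2=\tr U^4+3\tr U_0^4-4\tr(U_0^3U)=\tr U^4-\tr U_0^4-4\tr(U_0^3E).
\]
Since~$E^2=(U^2-U_0^2)-EU_0-U_0E$, we also have~$\tr E^4=\|E^2\|_\HS^2\leq(\alpha+2\beta)^2\leq3(\alpha^2+2\beta^2)$.
\end{proof}

\section{The Minimum Density of~\texorpdfstring{$\Tr_4$}{Tr4}}\label{sec:minimum}

In a random blow-up with parts of measures~$a_1,\dots,a_m$, the score on the~$j$th part is~$D_j$, where
\[
A_j=a_1+\dots+a_j,\qquad D_j=A_{j-1}+\frac{a_j}2.
\]
We first show that the score function of any tournamenton on a finite space has the same form, provided that the indicators of the parts are replaced by suitable orthogonal functions~$e_j$. Each step of the construction resembles a two-point Gauss--Radau quadrature for the lower end of the score distribution. Throughout, $t_+=\max(t,0)$, and the points of a finite probability space have positive measure.

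\begin{lemma}\label{lem:parts}
Let~$W$ be a tournamenton on a finite probability space, with score function~$s$. Then there are positive reals~$a_1,\dots,a_m$ with sum~$1$ and functions~$\one=g_0,g_1,\dots,g_m=0$ such that the following hold with~$e_j=g_{j-1}-g_j$.
\begin{enumerate}
\item[(i)] The functions~$e_1,\dots,e_m$ are pairwise orthogonal, and~$\|e_j\|^2=a_j$.
\item[(ii)] $s=\sum_{j=1}^mD_je_j$.
\item[(iii)] $g_j\leq1$ pointwise for every~$j$.
\item[(iv)] For~$1\leq i\leq m-2$, let~$\Gamma_i=\sum_{j=i+1}^{m-1}(a_j+a_{j+1})g_j$. Then each of the functions~$\Gamma_i$ and~$\Gamma_i-a_{i+1}g_{i+1}$ is the sum of a real multiple of~$g_i$ and a non-negative function.
\end{enumerate}
\end{lemma}

\begin{proof}
For~$t\geq0$, put
\[
\Lambda(t)=\frac{t^2}2-\int(t-s)_+.
\]
Every set~$S$ satisfies Landau's inequality~\cite{Lan53}, namely~$\int_Ss\geq\int_{S\times S}W=|S|^2/2$. Taking~$S=\{s<t\}$, we get~$\int(t-s)_+\leq t|S|-|S|^2/2\leq t^2/2$. Thus~$\Lambda\geq0$. Since~$s\leq1$ and~$\int s=1/2$, we have~$\Lambda(t)=(t-1)^2/2$ for~$t\geq1$.

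We construct the~$a_j$ and~$g_j$ recursively, together with thresholds~$0=\tau_0<\tau_1<\cdots$. Write~$s_j=\max(s,\tau_j)$, and let~$\nu_j$ be the finitely supported measure on~$[\tau_j,\infty)$ defined by
\[
\int F\dd\nu_j=\int_\Omega F(s_j)\,g_j^2.
\]
We maintain the conditions
\begin{equation}\label{eq:inv1}
A_j<1,\qquad\tau_j\geq A_j,\qquad g_j=1\text{ on }\{s\geq\tau_j\},
\end{equation}
\begin{equation}\label{eq:inv2}
\int(t-\sigma)_+\dd\nu_j(\sigma)=\frac{(t-A_j)^2}2-\Lambda(t)\qquad\text{for all }t\geq\tau_j.
\end{equation}
They hold for~$j=0$, where~$A_0=0$. For large~$t$ the right hand side of~\eqref{eq:inv2} is~$(1-A_j)\bigl(t-(1+A_j)/2\bigr)$. So~\eqref{eq:inv2} implies that~$\nu_j$ has mass~$1-A_j$ and barycenter~$(1+A_j)/2$.

\medskip\noindent\emph{Choice of the threshold.}
Suppose that~$\nu=\nu_{j-1}$ has at least two atoms. Let~$\sigma_0$ be the smallest one, and write~$A=A_{j-1}$. For~$t>\sigma_0$, put
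\[
\mu_1(t)=\int(t-\sigma)_+\dd\nu,\qquad\mu_2(t)=\int(t-\sigma)_+^2\dd\nu,\qquad R(t)=\frac{\mu_2(t)}{\mu_1(t)}.
\]
By~\eqref{eq:inv2} we have~$\mu_1(t)\leq(t-A)^2/2$. Hence the quadratic
\begin{equation}\label{eq:quadratic}
X^2-(t-A)X+\frac{\mu_1(t)}2
\end{equation}
has real roots. Its larger root~$\rho(t)$ is continuous in~$t$ and is at least~$(t-A)/2$.

We have~$\sigma_0\geq\tau_{j-1}\geq A$. In fact~$\sigma_0>A$, since otherwise the inequality~$\nu(\{\sigma_0\})(t-\sigma_0)\leq(t-A)^2/2$ would fail for~$t$ close to~$\sigma_0$. So for~$t$ slightly larger than~$\sigma_0$ we get
\[
R(t)=t-\sigma_0<\frac{t-A}2\leq\rho(t).
\]
For large~$t$, put~$\theta=t-(1+A)/2$. Then~$\mu_1(t)=(1-A)\theta$, the roots of~\eqref{eq:quadratic} are~$\theta$ and~$(1-A)/2$, and~$\rho(t)=\theta$. On the other hand, $R(t)=\theta+V/\theta>\theta$, where~$V>0$ is the variance of~$\nu/(1-A)$. By continuity we can choose~$\tau_j>\sigma_0$ with~$R(\tau_j)=\rho(\tau_j)$.

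Set~$a_j=\mu_1(\tau_j)/R(\tau_j)>0$. At~$t=\tau_j$, the larger root of~\eqref{eq:quadratic} is~$R(\tau_j)$ and the smaller one is~$a_j/2$. Their sum is~$\tau_j-A$, so
\begin{equation}\label{eq:gap}
R(\tau_j)=\tau_j-D_j\geq\frac{a_j}2.
\end{equation}
In particular, $\tau_j\geq A_j$.

\medskip\noindent\emph{The recursive step.}
Define
\[
\chi_j(\sigma)=\frac{(\tau_j-\sigma)_+}{\tau_j-D_j},\qquad e_j=g_{j-1}\,\chi_j(s_{j-1}),\qquad g_j=g_{j-1}-e_j.
\]
Clearly~$g_j=1$ on~$\{s\geq\tau_j\}$. By~\eqref{eq:gap} and the choice of~$a_j$, we have~$\int\chi_j\dd\nu=\int\chi_j^2\dd\nu=a_j$. In other words, $\ip{e_j}{g_{j-1}}=\|e_j\|^2=a_j$, and therefore
\begin{equation}\label{eq:orth}
\ip{e_j}{g_j}=0.
\end{equation}

The measure~$\nu_j$ agrees with~$\nu$ on~$(\tau_j,\infty)$. Its remaining mass is at the point~$\tau_j$ and equals
\[
\int_{\sigma\leq\tau_j}(1-\chi_j)^2\dd\nu=\nu([0,\tau_j])-a_j.
\]
Hence for~$t\geq\tau_j$ we obtain
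\[
\int(t-\sigma)_+\dd\nu-\int(t-\sigma)_+\dd\nu_j=\mu_1(\tau_j)+a_j(t-\tau_j)=a_j(t-D_j).
\]
The last expression equals~$(t-A_{j-1})^2/2-(t-A_j)^2/2$, which proves~\eqref{eq:inv2} for~$j$. The function~$\chi_j$ takes the value~$1$ at just one point and~$\nu$ has at least two atoms, so~$\nu_j\neq0$. Thus~$A_j<1$, and~\eqref{eq:inv1} holds as well.

The measure~$\nu_j$ has fewer atoms than~$\nu$. This is clear if~$\nu$ has two or more atoms in~$[0,\tau_j]$. If~$\sigma_0$ is the only one, then~$R(\tau_j)=\tau_j-\sigma_0$, so~$\chi_j(\sigma_0)=1$ and~$\nu_j$ has no atom at~$\tau_j$.

We therefore reach a measure~$\nu_{m-1}$ with a single atom. We finish by setting~$a_m=1-A_{m-1}$, $e_m=g_{m-1}$ and~$g_m=0$. The atom has mass~$a_m$ and is located at the barycenter~$D_m$, so
\begin{equation}\label{eq:last}
\|e_m\|^2=a_m,\qquad g_{m-1}s_{m-1}=D_me_m.
\end{equation}

\medskip\noindent\emph{Verification of (i)--(iv).}
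Let~$j<l\leq m$. By construction~$e_l=g_jF(s_j)$ for some function~$F$. On the support of~$e_j$ we have~$s_j=\tau_j$, so~$\ip{e_j}{e_l}=F(\tau_j)\ip{e_j}{g_j}=0$ by~\eqref{eq:orth}. This proves~(i).

Next, for~$1\leq j<m$ we have
\[
g_{j-1}s_{j-1}=D_je_j+g_js_j.
\]
Indeed, where~$s_{j-1}\geq\tau_j$ we have~$e_j=0$ and~$s_j=s_{j-1}$. Elsewhere~$s_j=\tau_j$, and the right hand side is~$\tau_jg_{j-1}-(\tau_j-D_j)e_j=g_{j-1}s_{j-1}$. Together with~\eqref{eq:last}, this gives
\begin{equation}\label{eq:tail}
g_is_i=\sum_{j=i+1}^mD_je_j\qquad(0\leq i<m).
\end{equation}
The case~$i=0$ is~(ii).

For~$1\leq j<m$ and~$\sigma\geq\tau_{j-1}\geq A_{j-1}$, it follows from~\eqref{eq:gap} that
\[
0\leq\chi_j(\sigma)\leq\frac{\tau_j-A_{j-1}}{\tau_j-D_j}=1+\frac{a_j/2}{\tau_j-D_j}\leq2.
\]
Since~$g_j=g_{j-1}(1-\chi_j(s_{j-1}))$, induction gives~$|g_j|\leq1$. This proves~(iii).

Finally, let~$1\leq i\leq m-2$. We have~$a_j+a_{j+1}=2(D_{j+1}-D_j)$, so summation by parts in~\eqref{eq:tail} yields~$\Gamma_i=2g_i(s_i-D_{i+1})$. As~$g_i=1$ wherever~$s_i\neq\tau_i$, this means that
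\[
\Gamma_i=2(\tau_i-D_{i+1})\,g_i+2(s-\tau_i)_+.
\]
For the same reason,
\[
g_{i+1}=\bigl(1-\chi_{i+1}(\tau_i)\bigr)g_i+\bigl(\chi_{i+1}(\tau_i)-\chi_{i+1}(s_i)\bigr).
\]
By~\eqref{eq:gap}, the function~$\chi_{i+1}$ is Lipschitz with constant~$2/a_{i+1}$. Hence~$a_{i+1}$ times the last bracket is at most~$2(s_i-\tau_i)=2(s-\tau_i)_+$, and~(iv) follows.
\end{proof}

We now compare~$W$ with the random blow-up whose parts have measures~$a_1,\dots,a_m$.

\begin{lemma}\label{lem:compare}
Let~$W$ be a tournamenton on a finite probability space. Then there are positive reals~$a_1,\dots,a_m$ with sum~$1$ and an operator~$M_0$ with~$\|M_0\|_\HS\leq2$ and~$\tr M_0^\ell=P_\ell(a)$ for all~$\ell\geq1$, such that~$E=M-M_0$ is skew-symmetric and
\[
c_3(W)=P_3(a),\qquad c_4(W)\geq P_4(a)+\tfrac13\tr E^4.
\]
\end{lemma}

\begin{proof}
Take~$a_j$, $g_j$ and~$e_j$ from Lemma~\ref{lem:parts}. Since~$\sum_je_j=\one$, part~(i) gives~$\ip{e_j}\one=a_j$. Define
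\[
U_0=\sum_{i,j=1}^m\sgn(i-j)\,e_i\otimes e_j,\qquad M_0=J+U_0.
\]
The operator~$M_0$ vanishes on the orthogonal complement of the~$e_j$, and
\begin{equation}\label{eq:triangular}
M_0e_j=a_j\Bigl(e_j+2\sum_{i>j}e_i\Bigr).
\end{equation}
Hence~$\tr M_0^\ell=P_\ell(a)$. Also, $\|M_0\|_\HS^2=\sum_{i,j}(1+\sgn(i-j))^2a_ia_j\leq4$. By~(ii),
\[
U_0\one=\sum_i\bigl(A_{i-1}-(1-A_i)\bigr)e_i=\sum_i(2D_i-1)e_i=2s-\one=d.
\]
So~$E=M-M_0=U-U_0$ is skew-symmetric and~$E\one=0$. Applying~\eqref{eq:traces} to both~$U$ and~$U_0$, we get
\[
c_3(W)=P_3(a),\qquad c_4(W)-P_4(a)=\tr U^4-\tr U_0^4.
\]
By Lemma~\ref{lem:convex}, it remains to prove that~$\tr(U_0^3E)\geq0$.

Put~$w_j=e_j+e_{j+1}$ for~$1\leq j<m$. We have~$U_0=\sum_ju_j\otimes e_j$, where~$u_j=\sum_i\sgn(i-j)e_i$. Since~$u_j-u_{j+1}=w_j$, summation by parts gives
\[
U_0=u_1\otimes\one-\sum_{j=1}^{m-1}w_j\otimes g_j=-\one\otimes u_1+\sum_{i=1}^{m-1}g_i\otimes w_i,
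\]
where the second form follows from the first by skew-symmetry. Using the first form on the left of~$E$ and the second on its right, we get~$U_0EU_0=-\sum_{i,j}\ip{g_j}{Eg_i}\,w_j\otimes w_i$. Consequently,
\begin{equation}\label{eq:linear}
\tr(U_0^3E)=-\sum_{i,j}\ip{w_i}{U_0w_j}\ip{g_j}{Eg_i}=2\sum_{1\leq i<j\leq m-1}\ip{w_j}{U_0w_i}\ip{g_j}{Eg_i}.
\end{equation}

We compute the two factors. From~$\ip{e_j}{U_0e_i}=\sgn(j-i)a_ia_j$ we get, for~$i<j$,
\[
\ip{w_j}{U_0w_i}=(a_i+a_{i+1})(a_j+a_{j+1})-\begin{cases}a_{i+1}^2&\text{if }j=i+1,\\0&\text{otherwise.}\end{cases}
\]
Let~$f_i=\one-g_i=e_1+\dots+e_i$. For~$i\leq j$, the function~$M_0g_j$ is orthogonal to~$f_i$ by~\eqref{eq:triangular}. As~$E$ is skew-symmetric and~$E\one=0$, it follows that
\begin{equation}\label{eq:corner}
\ip{g_j}{Eg_i}=\ip{f_i}{Eg_j}=\ip{f_i}{Mg_j}\qquad(i\leq j).
\end{equation}
Substituting these two formulas into~\eqref{eq:linear}, we arrive at
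\[
\tr(U_0^3E)=2\sum_{i=1}^{m-2}\Bigl(a_i\ip{f_i}{M\Gamma_i}+a_{i+1}\ip{f_i}{M(\Gamma_i-a_{i+1}g_{i+1})}\Bigr).
\]
The case~$j=i$ of~\eqref{eq:corner} says that~$\ip{f_i}{Mg_i}=0$. So, by~(iv), we may replace~$\Gamma_i$ and~$\Gamma_i-a_{i+1}g_{i+1}$ by non-negative functions without changing the sum. The function~$f_i$ is non-negative by~(iii), and so is the kernel~$M$. Hence every term is non-negative.
\end{proof}

The main result follows at once. For~$r\in[1,4/3]$, put
\[
h(r)=G(4-3r)+8(r-1).
\]

\begin{theorem}\label{thm:main}
Every tournamenton satisfies
\[
c_4\geq G(c_3),\qquad\text{or equivalently}\qquad r_4\geq h(r_3).
\]
For every value of~$c_3\in[0,1]$, equality is attained. In particular, \eqref{eq:LM} holds for all~$z\in(0,1]$.
\end{theorem}

\begin{proof}
On a finite space, Lemmas~\ref{lem:compare} and~\ref{lem:power} give~$c_4\geq P_4(a)\geq G(P_3(a))=G(c_3)$. An arbitrary~$W$ is the~$L^2$-limit of its averages~$W_n$ over a suitable refining sequence of finite partitions. Each~$W_n$ may be viewed as a tournamenton on a finite space, and~$c_3$, $c_4$ and~$G$ are continuous, so the inequality passes to the limit. Its two forms are equivalent by~\eqref{eq:r34}.

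For~$c>0$, the random blow-up with parts~$a(c)$ has~$c_3=c$ and~$c_4=G(c)$ by~\eqref{eq:sum}. The limit of transitive tournaments has~$c_3=c_4=0$.
\end{proof}

\begin{remark*}
Two applications of the Cauchy--Schwarz inequality give~$P_4(a)\geq P_3(a)^{3/2}$ on~$\cK$. The theorem thus has the simple consequence~$\phi(R_4)\geq3\,\phi(\vec C_3)^{3/2}$, which is tight for all random blow-ups with equal parts.
\end{remark*}

\section{Characterization of the Extremal Limits}\label{sec:extremal}

Chan, Grzesik, Kr\'al' and Noel~\cite[\S3]{CGKN20} discovered that random blow-ups are not the only extremal examples. Call~$W$ \emph{linear} if~$W(x,y)=1/2+\psi(x)-\psi(y)$ a.e.\ for some measurable function~$\psi$. They showed that for~$c_3\geq1/4$ the extremal tournamentons are exactly the linear ones. We prove that this accounts for all the freedom at every positive density.

We need two standard facts. First, if~$M$ is a Hilbert--Schmidt operator and~$\ell\geq2$, then~$\tr M^\ell=\sum\lambda^\ell$, where the non-zero eigenvalues~$\lambda$ of~$M$ are counted with algebraic multiplicity (Lidskii's theorem, see~\cite[Chapter~3]{Sim05}). Second, if~$M$ has a non-negative kernel and positive spectral radius, then this radius is an eigenvalue of both~$M$ and~$M^*$, with non-negative eigenfunctions (the Krein--Rutman theorem~\cite{KR48}).

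\begin{theorem}\label{thm:extremal}
Let~$W$ be a tournamenton with~$c_3(W)=c=qz^3+z'^3>0$, where~$q$ and~$z'$ are as in~\eqref{eq:qz}. Then~$c_4(W)=G(c)$ if and only if~$W$ is an ordered sum of~$q$ parts, of which one has measure~$z+z'$ and is linear, while each of the others has measure~$z$ and equals~$1/2$ a.e.
\end{theorem}

If~$z'=0$, then the value of~$c_3$ forces the linear part to have~$d=0$, so it equals~$1/2$ too.

\begin{proof}
The case~$q=1$ is due to~\cite{CGKN20}, and we include a short argument for it. Here~$z+z'=1$, so~$v=zz'$ and~$G(c)=1-4v+2v^2$. Let~$U_0=d\otimes\one-\one\otimes d$ and~$E=U-U_0$. Then~$U_0^3=-vU_0$ and~$\tr U_0^4=2v^2$. Moreover~$E\one=0$, which gives~$\tr(U_0E)=0$. By~\eqref{eq:traces} and Lemma~\ref{lem:convex}, we have~$c_4=G(c)$ if and only if~$U=U_0$, and this holds if and only if~$W$ is linear.

For general~$q$, suppose first that~$W$ has the stated form. By~\eqref{eq:sum}, its linear part has~$c_3=(z^3+z'^3)/(z+z')^3$. By the case~$q=1$, this part has~$c_4=(z^4+z'^4)/(z+z')^4$. So~$c_4(W)=G(c)$.

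\medskip

For the converse, we use induction on the number of positive entries of~$a(c)$. Assume that~$c_4(W)=G(c)$ and~$q\geq2$. We begin by finding the spectrum of~$M$.

Let~$W_n\to W$ be as in the proof of Theorem~\ref{thm:main}. Apply Lemma~\ref{lem:compare} to~$W_n$, and denote the resulting objects by~$a^{(n)}$ (sorted so that it lies in~$\cK$), $M_{0,n}$ and~$E_n$. Then~$P_3(a^{(n)})\to c$ and
\[
G(P_3(a^{(n)}))\leq P_4(a^{(n)})\leq c_4(W_n)-\tfrac13\tr E_n^4.
\]
Hence~$\tr E_n^4\to0$ and~$P_4(a^{(n)})\to G(c)$. In particular, the operator norm~$\|E_n\|$ tends to~$0$. By compactness of~$\cK$ and Lemma~\ref{lem:power}, we also have~$a^{(n)}\to a(c)$. Both~$2W_n$ and~$M_{0,n}$ have Hilbert--Schmidt norm at most~$2$, so for~$\ell\geq3$ telescoping gives
\[
|c_\ell(W_n)-P_\ell(a^{(n)})|\leq\ell\,2^{\ell-1}\|E_n\|\longrightarrow0.
\]
Therefore~$\tr M^\ell=qz^\ell+z'^\ell$ for all~$\ell\geq3$. By Lidskii's theorem, the series~$\sum_{\ell\geq3}\zeta^\ell\tr M^\ell$ extends to the meromorphic function~$\sum_\lambda(\lambda\zeta)^3/(1-\lambda\zeta)$. Comparing poles and residues, we see that~$M$ has spectral radius~$z$, and that~$z$ is an eigenvalue of algebraic multiplicity~$q\geq2$.

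Choose non-zero functions~$f,f'\geq0$ with~$Mf=zf$ and~$M^*f'=zf'$. Any real~$u$ with~$Mu=zu$ satisfies~$z\|u\|^2=\ip u{Mu}=\ip u\one^2$. So no non-zero eigenfunction for~$z$ is orthogonal to~$\one$, and the eigenspace is spanned by~$f$. Since~$q\geq2$, there is then a function~$u$ with~$Mu-zu=f$, and
\[
\ip{f'}f=\ip{M^*f'-zf'}u=0.
\]
It follows that~$\Omega_2=\{f>0\}$ and~$\Omega_1=\Omega\setminus\Omega_2$ both have positive measure. As~$Mf=0$ a.e.\ on~$\Omega_1$, we have~$W=0$ a.e.\ on~$\Omega_1\times\Omega_2$. Thus~$W$ is the ordered sum of its restrictions~$W^{(1)}$ and~$W^{(2)}$ to these sets.

Let~$b\in\cK$ be obtained by merging the two sequences~$|\Omega_i|\,a(c_3(W^{(i)}))$. By~\eqref{eq:sum} and Theorem~\ref{thm:main}, we have~$P_3(b)=c$ and~$P_4(b)\leq c_4(W)=G(c)$. By Lemma~\ref{lem:power}, $b=a(c)$, and both~$W^{(i)}$ attain equality in Theorem~\ref{thm:main}. Since~$P_1(b)=1$, both have~$c_3>0$, and the inductive hypothesis applies to them.

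The positive entries of one of the two merged sequences all equal~$z$, so the corresponding restriction is a random blow-up with parts of measure~$z$. If the other sequence also contains~$z$, we are done. Otherwise its only positive entry is~$z'$, and it corresponds to a single part of measure~$z'$ on which~$W=1/2$. We join this part to the adjacent part of measure~$z$. The union is linear, with~$\psi$ taking the values~$0$ and~$1/2$.
\end{proof}

\section{Larger Transitive Tournaments}\label{sec:larger}

We first pass from~$k=4$ to all larger~$k$. The argument is a variant of the induction in~\cite{CR17}, in the style of the Moon--Moser inequality for cliques~\cite{MM62}.

\begin{theorem}\label{thm:allk}
For every~$k\geq4$, every tournamenton satisfies
\[
r_k\geq r_3\left(\frac{h(r_3)}{r_3}\right)^{k-3}\geq r_3^{k-2}\geq1,
\]
and the middle inequality is strict whenever~$r_3>1$.
\end{theorem}

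\begin{proof}
For~$j\geq1$, consider the measure on~$\Omega^j$ with density~$\prod_{i<l}2W(x_i,x_l)$, and the function~$N(x_1,\dots,x_j)=\int\prod_i2W(x_i,y)\dd y$. The integrals of~$1$, $N$ and~$N^2$ against this measure are~$r_j$, $r_{j+1}$ and~$r_{j+2}$; the last of these uses~$W(y,y')+W(y',y)=1$. By the Cauchy--Schwarz inequality, $r_jr_{j+2}\geq r_{j+1}^2$. Since~$r_1=r_2=1$, the ratios~$r_{j+1}/r_j$ are at least~$1$ and non-decreasing. In particular,
\begin{equation}\label{eq:monotone}
r_k\geq r_3(r_4/r_3)^{k-3}\geq r_4,
\end{equation}
and Theorem~\ref{thm:main} gives the first inequality.

Applying~\eqref{eq:r34} to a tournamenton with~$r_3=r$ and~$r_4=h(r)$, we get~$h(r)\geq4r-3$. Finally, $4r-3\geq r^2$ on~$[1,4/3]$, with equality only at~$r=1$.
\end{proof}

The case of equality in~\eqref{eq:CR} is also recovered: if~$r_k=1$ for some~$k\geq4$, then~$r_4=1$ by~\eqref{eq:monotone}, and~$U=0$ by~\eqref{eq:r34}.

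Near the quasi-random point, a different induction gives the exact constant for every~$k$.

\begin{theorem}\label{thm:slope}
For every fixed~$k\geq3$, as~$v\to0$ we have
\[
\min\{r_k(W):r_3(W)=1+v\}=1+\left(\binom k3+o(1)\right)v.
\]
\end{theorem}

\begin{proof}
For the upper bound, let~$v\leq1/4$ and take~$U(x,y)=d(x)-d(y)$, where~$d=\pm\sqrt v$ on two halves of~$\Omega$. Expand the product~$\prod_{i<j}(1+U(x_i,x_j))$. Single edges and pairs of disjoint edges integrate to~$0$, and the three pairs of edges inside a triple contribute~$v+v-v$. Hence~$r_3=1+v$ and~$r_k=1+\binom k3v+O(v^{3/2})$.

For the lower bound, we prove the following by induction on~$k$. For every~$\epsilon\in(0,1)$ there is~$\eta>0$ such that all tournamentons satisfy
\begin{equation}\label{eq:truncated}
r_k\geq1+(1-\epsilon)\binom k3\min(v,\eta).
\end{equation}
For~$k=3$ this follows from~\eqref{eq:r34}. Let~$k\geq4$, and put
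\[
B(x,y)=\int U(x,y')U(y,y')\dd y',\qquad b(x)=\int B(x,y)^2\dd y.
\]
Then~$\int b=\tr U^4$, so~\eqref{eq:monotone} and~\eqref{eq:r34} give~$r_k\geq1+4v+\int b$. It therefore suffices to prove that~$r_k\geq1+(1-\epsilon)\binom k3v$ when~$0<v\leq v_0$ and~$\int b\leq\binom k3v$, for some~$v_0=v_0(k,\epsilon)>0$; we can then take~$\eta=v_0/\binom k3$. All asymptotic notation below refers to~$v\to0$ and is uniform in~$W$.

Let~$\alpha_\pm(x)=1\pm d(x)$. When~$\alpha_\pm(x)>0$, let~$W_x^\pm$ be the tournamenton~$W$ considered with the probability measure~$(1\pm U(x,y))\dd y/\alpha_\pm(x)$. These are the out- and in-neighborhoods of~$x$. Singling out the first or the last vertex of~$\Tr_k$, we get, for either sign,
\begin{equation}\label{eq:link}
r_k(W)=\int\alpha_\pm(x)^{k-1}\,r_{k-1}(W_x^\pm)\dd x,
\end{equation}
where the integrand is~$0$ if~$\alpha_\pm(x)=0$. The function~$d$ of~$W_x^\pm$ is~$y\mapsto(d(y)\pm B(x,y))/\alpha_\pm(x)$. So the parameter~$v_\pm(x)$ of~$W_x^\pm$ satisfies
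\[
\alpha_\pm(x)^3v_\pm(x)=\int(1\pm U(x,y))\bigl(d(y)\pm B(x,y)\bigr)^2\dd y.
\]
Averaging over the two signs, we obtain
\begin{equation}\label{eq:average}
\tfrac12(\alpha_+^3v_++\alpha_-^3v_-)=v+b+2X,\qquad X(x)=\int U(x,y)B(x,y)d(y)\dd y.
\end{equation}
Here~$|X|\leq\sqrt{vb}$ by the Cauchy--Schwarz inequality. Also~$\int X=0$, because for each~$y$ the product~$U(x,y)U(x,y')U(y,y')$ changes sign when~$x$ and~$y'$ are exchanged.

Let~$Z=\{x:d(x)^2+b(x)\leq\sqrt v\}$. By Markov's inequality, $|\Omega\setminus Z|=O(\sqrt v)$. Hence
\[
\Bigl|\int_ZX\Bigr|=\Bigl|\int_{\Omega\setminus Z}X\Bigr|\leq\Bigl(v\,|\Omega\setminus Z|\int b\Bigr)^{1/2}=o(v).
\]
Uniformly on~$Z$ we have~$\alpha_\pm=1+o(1)$, and then~$v_\pm=o(1)$ by~\eqref{eq:average}. Now average~\eqref{eq:link} over the two signs. Use the inductive hypothesis with~$\epsilon/2$ on~$Z$, where~$v_\pm$ is eventually smaller than the corresponding~$\eta$, and use~$r_{k-1}\geq1$ outside~$Z$. This gives
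\begin{align*}
r_k&\geq\frac12\int(\alpha_+^{k-1}+\alpha_-^{k-1})+\Bigl(1-\frac\epsilon2\Bigr)\binom{k-1}3(1-o(1))\int_Z(v+b+2X)\\
&\geq1+\binom{k-1}2v+\Bigl(1-\frac\epsilon2-o(1)\Bigr)\binom{k-1}3v.
\end{align*}
Since~$\binom{k-1}2+\binom{k-1}3=\binom k3$, this proves~\eqref{eq:truncated}.
\end{proof}

\begin{remark*}
The random blow-up with parts~$1-z'$ and~$z'$ has~$v=z'(1-z')$ and
\[
r_k=\sum_{j=0}^k2^{j(k-j)}z'^j(1-z')^{k-j}=1+(2^{k-1}-k)v+O(v^2)\qquad(z'\to0).
\]
The coefficient~$2^{k-1}-k=\sum_{j\geq2}\binom{k-1}j$ equals~$\binom k3$ for~$k=3,4$ and exceeds it for~$k\geq5$. Thus, for~$k\geq 5$ and small~$v>0$, this blow-up does not minimize the density of~$\Tr_k$ at the given density of~$\Tr_3$.
\end{remark*}

\end{document}
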